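\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.5in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\wt}{\widetilde}
\newcommand{\Sq}{\mathrm{Sq}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{Nonzero Products of Every Length in the 2-Primary Stable Stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $2$-primary stable homotopy groups of spheres contain nonzero products of arbitrarily many elements of positive degree. The factors come from Mahowald's $\eta_j$ family, and with four or more factors the product is hidden in the Adams spectral sequence. We detect these products in a Moore spectrum whose cells correspond to the non-surviving classes $h_j$ and $h_{j-1}^2$. This Moore spectrum is identified using a hidden $2$-extension in $\F_2$-synthetic spectra.
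\end{abstract}
\maketitle

Nishida's theorem says that every element of positive degree in the stable homotopy ring of spheres is nilpotent \cite{Nis}. It does not say whether, at a fixed prime, the ideal formed by these elements is nilpotent. The powers of $\beta_1$ give long products when the prime is large \cite[Chapter 7]{Rav}, but only finitely many at each prime. At the prime $2$, methods based on topological modular forms show that $\bar\kappa^6\neq 0$ \cite{BHHM} and produce many periodic families of products \cite{CD}, again of bounded length. On the Adams $E_2$-page there is no bound, since Davis proved that a nonzero class in a positive stem has nonzero product with $h_j$ for all large $j$ \cite{Dav}. However, these $h_j$ do not survive.

In 2005 Hovey asked whether every nonzero stable class has a nonzero product with some class of positive degree. Kuhn replied that this would give nonzero products of arbitrary length, and recalled such questions being left open in the 1980s \cite{HK}. We settle the problem of arbitrary length at the prime $2$. For $j\geq 3$, let $\eta_j\in\pi_{2^j}$ be any $2$-primary class detected by $h_1h_j$. Such classes exist by a theorem of Mahowald \cite{Mah}.

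\begin{thm}\label{thm:long}
For every $k$, the product $\eta_{j_1}\eta_{j_2}\cdots\eta_{j_k}$ is nonzero, provided that $j_1$ is large in terms of $k$ and each later $j_i$ is large in terms of $k,j_1,\dots,j_{i-1}$. In particular, the ideal of positive degree elements in the $2$-primary stable homotopy ring is not nilpotent.
\end{thm}

We will deduce this from a homotopical counterpart of Davis' theorem. Let $v$ be a generator of $\pi_2(\Ss/2)\cong\Z/4$. It projects to $\eta$ on the top cell.

\begin{thm}\label{thm:step}
Let $X$ be a finite spectrum and let $x\in\pi_mX$. If $x\otimes v$ is nonzero in $\pi_{m+2}(X\otimes\Ss/2)$, then $x\eta_j\neq0$ for all sufficiently large $j$.
\end{thm}

Our starting point is Burklund's resolution of the $2$-extension in the $54$-stem \cite{Bur}. There, classes which are absent from the Adams $E_\infty$-page, but present in $\F_2$-synthetic spectra, are used to settle a multiplicative question about classes which survive. We apply this idea to $h_j$ and $h_{j-1}^2$. Modulo $\tau^2$, the differential $d_2(h_j)=h_0h_{j-1}^2$ assembles them into a Moore spectrum, and $\eta_j$ is the image of $v$. Unlike $\eta$, the class $v$ has nonzero smash powers of every length. To make use of this we build an invariant going the other way, from the stems near $2^j$ to the homotopy of a complex with two cells. A synthetic $2$-extension then shows that this complex is a mod $2$ Moore spectrum and that $\eta_j$ goes to $\pm v$.

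All spectra are $2$-local and homology has $\F_2$ coefficients. We index synthetic homotopy groups by stem and Adams filtration. Thus $\tau\in\pi_{0,-1}$, the class $\wt2\in\pi_{0,1}$ satisfies $\tau\wt2=2$, and the categorical suspension is $\Sigma^{1,-1}$. We need the following facts from \cite[\S4]{Pst} and \cite[\S9]{BHS}.

\begin{itemize}
\item There is a functor $\nu$ from spectra to synthetic spectra, and inverting $\tau$ (\emph{realization}) recovers $Y$ from $\nu Y$. We have $\pi_{n,0}\nu Y=\pi_nY$, and the image of $\pi_{n,s}\nu Y$ in this group consists of the classes of Adams filtration at least $s$.
\item Synthetic spectra have a $t$-structure whose heart is the category of comodules over the dual Steenrod algebra. The object $\nu Y/\tau$ is the comodule $H_*Y$, and $\pi_{n,s}(\nu Y/\tau)=\Ext^{s,n+s}(H_*Y)$. A homotopy class detected by $a\in\Ext^{s,n+s}$ has a lift to $\pi_{n,s}$ which reduces to $a$.
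\item The map $C\tau^2\to C\tau$ is a map of commutative algebras with fiber $\Sigma^{0,-1}C\tau$. The associated boundary map $\partial$ is the Adams $d_2$.
\item For the sphere, $\pi_{1,s}=0$ when $s\geq2$, $\pi_{2,s}=0$ when $s\geq3$, and $\pi_{2,1}=\Z/2\{\tau\wt\eta^2\}$, where $\wt\eta\in\pi_{1,1}$ lifts $\eta$.
\end{itemize}

Throughout we write $N=2^j$ and $M=2^{j-1}$. We begin with the $2$-extension.

\begin{lem}\label{lem:ext}
For $j\geq5$, the class $2\eta_j-\eta_{j-1}^2$ has Adams filtration at least $5$.
\end{lem}

\begin{proof}
Let $Q$ be the cofiber of $2=\tau\wt2$ on the synthetic sphere. Write $i\in\pi_{0,0}Q$ for its bottom cell and $b\in\pi_{1,-1}(Q/\tau)$ for its top cell, so that $\partial b=h_0i$. Since $\wt2\wt\eta=0$, the class $\wt\eta$ on the top cell lifts to some $\wt v\in\pi_{2,0}Q$. This lift reduces to $h_1b$ and realizes to $\pm v$. The class $\wt2\wt v$ comes from $\pi_{2,1}$ of the bottom cell, and it is nonzero because $2v\neq0$. Therefore
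\[ \wt2\,\wt v=\tau\wt\eta^2 i. \]
Note that for $y\in\pi_{*,*}C\tau^2$ the class $\tau y$ depends only on the reduction of $y$ modulo $\tau$, and vanishes if this reduction is in the image of $\partial$.

\begin{itemize}
\item Being a square, $h_{j-1}^2$ is a $d_2$-cycle, so it lifts to $\theta\in\pi_{N-2,2}C\tau^2$. The differential $d_2(h_j)=h_0h_{j-1}^2\neq0$ \cite{Wan} gives $2\theta=\tau\wt2\theta=0$. Hence $\theta$ extends to a map $e\colon\Sigma^{N-2,2}Q\to C\tau^2$.
\item The $C\tau^2$-linear extension of $e$ commutes with $\partial$. So $e(b)\in\Ext^{1,N}$ satisfies $\partial e(b)=h_0h_{j-1}^2$, which forces $e(b)=h_j$. It follows that $e(\wt v)$ reduces to $h_1h_j$.
\item The group $\Ext^3$ is spanned by triple products of the $h_i$ and by the $c_i$ \cite{Wan}, and $h_0h_1=0$. Hence $\Ext^{3,N+3}=0$, and $h_1h_j$ has only one lift to $C\tau^2$. So $e(\wt v)$ is the image of a lift $\wt\eta_j\in\pi_{N,2}$ of $\eta_j$.
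\item Both $\wt\eta^2\theta$ and $\wt\eta_{j-1}^2$ reduce to $h_1^2h_{j-1}^2$. In $C\tau^2$ we therefore have
\[ \wt2\,\wt\eta_j=\tau\wt\eta^2\theta=\tau\wt\eta_{j-1}^2. \]
\end{itemize}
Thus $\wt2\,\wt\eta_j-\tau\wt\eta_{j-1}^2$ lies in $\tau^2\pi_{N,5}$, and we conclude by inverting $\tau$.
\end{proof}

Our invariant is built from the Tate diagonal. Let $\sigma$ be the sign representation of $C_2$, let $P_n=(S^{n\sigma})_{hC_2}$ be the stunted projective spectrum with bottom cell in dimension $n$, and put
\[ W_k(Y)=(S^{-k\sigma}\otimes Y\otimes Y)_{hC_2}. \]
So $W_k(S^m)=\Sigma^mP_{m-k}$, and if $Y$ is $a$-connective then $W_k(Y)$ is $(2a-k)$-connective. We use four standard properties of this construction.

\begin{itemize}
\item The Tate diagonal \cite[\S III.1]{NS} gives maps $\delta\colon\Sigma^{-1}Y\to W_k(Y)$, natural in $Y$ and compatible as $k$ varies.
\item For $Y$ bounded below and of finite type, $\delta$ induces Singer's map on cohomology: $\delta^*(t^r\otimes y\otimes y)=\Sq^{|y|+r+1}y$, where $t$ is the generator of $H^1BC_2$ and $r\geq-k$ \cite{LNR}.
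\item For such $Y$, the map $\Sigma^{-1}Y\to\lim_kW_k(Y)$ is an equivalence after $2$-completion, and $\Ext(H_*\Sigma^{-1}Y)\to\lim_k\Ext(H_*W_k(Y))$ is an isomorphism. This is Lin's theorem \cite{Lin,LDMA}, as extended in \cite{AGM,LNR}.
\item Write $Y_j\approx Y_j'$ if two sequences of spectra are related by a zigzag of maps whose connectivity tends to infinity with $j$. The bundle $M\sigma$ is stably trivial over a skeleton of $BC_2$ whose dimension tends to infinity with $j$. This gives James periodicity, in the form $\Sigma^{-M}(S^{M\sigma}\otimes E)_{hC_2}\approx E_{hC_2}$, naturally in bounded below spectra $E$ with $C_2$-action. In particular,
\begin{gather}
\Sigma^{-M}P_{M-c}\approx P_{-c}\approx\Sigma^{-N}P_{N-c},\label{eq:james1}\\
\Sigma^{-N}W_c(\Sigma^MY)\approx W_c(Y),\qquad
\Sigma^{-N}W_c(P_{M-c})\approx W_c(P_{-c}),\label{eq:james2}
\end{gather}
naturally in $Y$ and compatibly as $c$ varies.
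\end{itemize}

From now on $c$ runs through the positive odd integers, so that $P_{-c}$ and $W_c(P_{-c})$ have finite homotopy groups. Let $\iota\colon S^{-1}\to P_{-c}$ be the map $\delta$ for $Y=S^0$, and let $\iota'=\delta\circ\Sigma^{-1}\iota\colon S^{-2}\to W_c(P_{-c})$. Applying Lin's theorem once for $\iota$ and twice for $\iota'$, we obtain equivalences with $2$-completed spheres
\begin{equation}\label{eq:lin}
S^{-1}\simeq\lim_cP_{-c},\qquad S^{-2}\simeq\lim_cW_c(P_{-c}),
\end{equation}
together with the corresponding isomorphisms on $\Ext$.

The long exact sequence for $\tau^s$ places $\pi_{n,s}\nu Y$ between $\pi_*Y$ and $\pi_{*,*}(\nu Y/\tau^s)$, and the latter is built from finitely many $\Ext$ groups in each degree. Consequently $\pi_{n,s}\nu Y$ is finite for $Y=P_{-c}$ and $Y=W_c(P_{-c})$, and it is unchanged by a sufficiently connected map. The five lemma identifies the limits over $c$ of the groups $\pi_{0,s}$ with the groups $\pi_{1,s}$ and $\pi_{2,s}$ of the sphere. Hence
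\begin{equation}\label{eq:van}
\lim_c\pi_{0,s}\nu P_{-c}=0\ \ (s\geq2),\qquad
\lim_c\pi_{0,s}\nu W_c(P_{-c})=0\ \ (s\geq3).
\end{equation}
We will use freely that limits of towers of finite groups are exact, and that a tower of nonempty finite sets has a nonempty limit.

Next we define Hopf invariants. Let $Z_k(Y)=\cof(\delta)$, so there is a natural cofiber sequence
\[ W_k(Y)\to Z_k(Y)\to Y. \]
Call a finite spectrum $L$ \emph{narrow} if its cells lie in an interval $[a,b]$ with $b<2a-k$. For connectivity reasons, $Z_k(L)\to L$ then has a unique section $s_L$. For a map $\alpha\colon L\to Y$ we put
\[ \HH(\alpha)=Z_k(\alpha)\circ s_L\colon L\to Z_k(Y). \]
This is a lift of $\alpha$, comp&#97;tible as $k$ varies, and $\HH(0)=0$. For $g\colon Y\to Y'$ we have $\HH(g\alpha)=Z_k(g)\HH(\alpha)$. If $x\colon L'\to L$ is a map of narrow spectra and $\dim L'<2a-k$, then $[L',W_k(L)]=0$, and so
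\begin{equation}\label{eq:nat}
\HH(\alpha x)=\HH(\alpha)x.
\end{equation}
Applying \eqref{eq:nat} to the diagonal and the two inclusions $L\to L\oplus L$ shows that $\HH$ is additive.

To compare $\HH$ with the Adams filtration we lift $Z_k(Y)$ to the synthetic spectrum
\[ \wt Z_k(Y)=\fib\big(\nu Y\to\nu\Sigma W_k(Y)\big), \]
which sits in a cofiber sequence $\Sigma^{0,1}\nu W_k(Y)\to\wt Z_k(Y)\to\nu Y$.

\begin{lem}\label{lem:fil}
If $n>k$ and $\alpha\in\pi_nY$ has Adams filtration at least $s$, then $\HH(\alpha)$ is the realization of a class in $\pi_{n,s}\wt Z_k(Y)$.
\end{lem}

\begin{proof}
Suppose that $f\colon Y'\to Y''$ is zero on homology. Then so is $W_k(f)$, because $\F_2\otimes W_k(Y')$ is a functor of the $\F_2$-module $\F_2\otimes Y'$. Now $\wt Z_k(Y')/\tau$ is the fiber of a map in the heart, and $f$ induces zero on both the source and the target of that map. The heart is an ordinary category, so $\wt Z_k(f)$ is null modulo $\tau$, and hence divisible by $\tau$.

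Since $\alpha$ is a composite of $s$ such maps, $\wt Z_k(\alpha)$ is divisible by $\tau^s$. Finally, $\delta$ is null on $S^n$, so $s_{S^n}$ lifts to a map $\nu S^n\to\wt Z_k(S^n)$.
\end{proof}

Take $k=c$ and let $j$ be large compared with $c$. The section $s_{S^M}$ gives a splitting $Z_c(S^M)\simeq S^M\oplus\Sigma^MP_{M-c}$. For $\alpha\colon L\to S^0$ with $\Sigma^ML$ narrow, we define
\[ \phi(\alpha)\colon L\to P_{M-c}\qquad\text{by}\qquad \HH(\Sigma^M\alpha)=(\Sigma^M\alpha,\ \Sigma^M\phi(\alpha)). \]
The splitting lifts to $\wt Z_c(S^M)$. So Lemma~\ref{lem:fil} shows that, on homotopy groups, $\phi$ lowers Adams filtration by at most one.

In order to let $j$ tend to infinity we fix a nonprincipal ultrafilter $\U$ on the set of indices $j$. For a sequence of spectra put $(Y_j)^\U=\colim_{U\in\U}\prod_{j\in U}Y_j$. This is an exact functor, and $[K,(Y_j)^\U]$ is the ultraproduct of the groups $[K,Y_j]$ when $K$ is finite. It turns $\approx$ into an equivalence, and $(Y)^\U\simeq Y$ when $Y$ has finite homotopy groups. Thus a family of classes in $\pi_MP_{M-c}$, or in $\pi_NP_{N-5c}$, which is compatible in $c$ determines through \eqref{eq:james1} and \eqref{eq:lin} a \emph{limiting value} in
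\[ \lim_c\pi_0P_{-c}=\Z/2\{\iota\eta\}. \]

\begin{lem}\label{lem:first}
The classes $\phi(\eta_{j-1})\in\pi_MP_{M-c}$ have limiting value $\iota\eta$. So do the images of the classes $\phi(\eta_j)$ in $\pi_NP_{N-5c}$.
\end{lem}

\begin{proof}
Let $n=2^l$ be $M$ or $N$. Two choices of $\eta_l$ differ by a class of filtration at least $3$, so their images under $\phi$ differ by a class of filtration at least $2$. By \eqref{eq:van} the limiting value does not depend on the choice, and we may use the classes constructed in \cite{Mah}. These are composites
\[ S^n\xrightarrow{\ g\ }F\xrightarrow{\ f\ }S^0, \]
where $F$ is a finite spectrum with cells in $[7n/8,\,n-1]$ and $H^{n-1}F=\F_2$, the map $g$ projects to $\eta$ on the top cell, and $\Sq^nu\neq0$ for the bottom class $u\in H^0(Cf)$. The spectrum $\Sigma^MF$ is narrow and \eqref{eq:nat} gives $\phi(fg)=\phi(f)g$.

Let $Y=\Sigma^MCf$. The cofiber of $\HH(\Sigma^Mf)\colon\Sigma^MF\to Z_c(S^M)$ is an extension of $Y$ by $W_c(S^M)$, and it maps to $Z_c(Y)$ over $Y$. Comparing boundary maps, we find that $\delta$ for $Y$ is, up to sign, the composite
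\[ \Sigma^{-1}Y\to\Sigma^MF\xrightarrow{\ \Sigma^M\phi(f)\ }W_c(S^M)\to W_c(Y). \]
By Singer's formula, $\phi(f)^*$ sends the generator of $H^iP_{M-c}$ to $\Sq^{i+1}u\in H^{i+1}Cf\cong H^iF$. For degree reasons $\Sq^{2^a}u=0$ when $2^a<n$, and therefore $\Sq^{i+1}u=0$ when $0<i+1<n$. It follows that $\phi(f)_*$ is the composite of comodule maps
\[ H_*F\to H_{n-1}F\to H_*P_{M-c}, \]
the second of which hits the generator $e_{n-1}$.

Thus $\phi(f)g$ is represented by $h_1e_{n-1}\in\Ext^1$. After projecting to $P_{M-c}$ or $P_{N-5c}$ and applying periodicity, this becomes $\iota_*(h_1)$. By Lin's theorem $\iota_*(h_1)\neq0$ for large $c$. A homotopy class represented by a nonzero element of $\Ext^1$ is nonzero, so the limiting value is nonzero.
\end{proof}

We now take a second Hopf invariant. Put $V_c=W_c(P_{M-c})$ and $B_c=P_{N-5c}$. The spectrum $V_c$ is $(N-3c)$-connective, while the fiber of $P_{M-c}\to B_c$ has dimension $N-5c-1$. Hence $\delta\colon\Sigma^{-1}P_{M-c}\to V_c$ factors through $\Sigma^{-1}B_c$, uniquely and compatibly as $c$ varies. Let
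\[ T_c=\cof(\Sigma^{-1}B_c\to V_c),\qquad \wt T_c=\fib(\nu B_c\to\nu\Sigma V_c). \]
There is a map $\wt Z_c(P_{M-c})\to\wt T_c$ which realizes to a map $Z_c(P_{M-c})\to T_c$.

Let $K$ be a finite spectrum and let $j$ be large compared with $c$ and $K$. For $\alpha\colon\Sigma^NK\to S^0$ we define $\Phi_c(\alpha)$ to be the composite
\[ \Sigma^NK\xrightarrow{\ \HH(\phi(\alpha))\ }Z_c(P_{M-c})\to T_c. \]
Set $T=\lim_c(\Sigma^{-N}T_c)^\U$. By \eqref{eq:james1}, \eqref{eq:james2} and \eqref{eq:lin} there is a cofiber sequence of $2$-complete spectra
\begin{equation}\label{eq:T}
S^{-2}\xrightarrow{\ D\ }S^{-2}\to T\to S^{-1}
\end{equation}
for some $2$-adic integer $D$. The groups $[K,(\Sigma^{-N}T_c)^\U]$ are finite, so their limit is $[K,T]$. Therefore the $\Phi_c$ assemble into a homomorphism
\[ \Phi\colon\prod_j[\Sigma^NK,S^0]\to[K,T]. \]
It is natural in $K$ by \eqref{eq:nat}, and it vanishes on any sequence which is zero on a set of indices in $\U$.

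\begin{lem}\label{lem:moore}
There is an equivalence $T\simeq\Sigma^{-2}\Ss/2$ which takes $z=\Phi\big((\eta_j)_j\big)\in\pi_0T$ to $\pm v$.
\end{lem}

\begin{proof}
We will show that $2z\neq0$ by applying $\Phi$ to Lemma~\ref{lem:ext}. Let $w\in\pi_0T$ be the image of $\eta^2\in\pi_0S^{-2}$.

\begin{itemize}
\item By Lemma~\ref{lem:first}, $z$ maps to $\eta\in\pi_0S^{-1}$. So $D\eta=0$ and $D$ is even. Then \eqref{eq:T} shows that $w\neq0$.

\item We claim that $\Phi\big((\eta_{j-1}^2)_j\big)=w$. Put $y=\phi(\eta_{j-1})\colon S^M\to P_{M-c}$. By \eqref{eq:nat} we have $\phi(\eta_{j-1}^2)=y\circ\Sigma^M\eta_{j-1}$, and so
\[ \HH(\phi(\eta_{j-1}^2))=Z_c(y)\circ\HH(\Sigma^M\eta_{j-1})=Z_c(y)\circ(\Sigma^M\eta_{j-1},\ \Sigma^My). \]
The summand $S^M$ of $Z_c(S^M)$ maps trivially to $T_c$, which is $(N-5c)$-connective. Hence $\Phi_c(\eta_{j-1}^2)$ is the image of $W_c(y)\circ\Sigma^My\in\pi_NV_c$. By Lemma~\ref{lem:first} and \eqref{eq:james2}, in the ultraproduct this class becomes
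\[ W_c(\iota\eta)\circ\iota\circ\eta=\delta\circ\Sigma^{-1}(\iota\eta)\circ\eta=\iota'\eta^2. \]
The first equality is the naturality of $\delta$ for the map $\iota\eta\colon S^0\to P_{-c}$. This proves the claim.

\item We claim that $\Phi$ vanishes on any sequence $\alpha_j\in\pi_N$ of classes of Adams filtration at least $5$. The class $\phi(\alpha_j)$ has filtration at least $4$, so by Lemma~\ref{lem:fil} the class $\Phi_c(\alpha_j)$ lifts to $\pi_{N,4}\wt T_c$. The ultraproduct $G_c$ of these groups sits in an exact sequence
\[ \pi_{0,3}\nu W_c(P_{-c})\to G_c\to\pi_{0,4}\nu P_{-5c}. \]
So $G_c$ is finite, and $\lim_cG_c=0$ by \eqref{eq:van}. By finiteness the lifts can be chosen compatibly in $c$, and they are then zero.

\item Combining the last two points with Lemma~\ref{lem:ext} gives $2z=w\neq0$.
\end{itemize}

If $D$ were divisible by $4$, then twice any lift of $\eta$ would be $\langle D,\eta,2\rangle=(D/2)\eta^2=0$. Hence $D$ is twice a unit, $T\simeq\Sigma^{-2}\Ss/2$, and $z$ generates $\pi_0T\cong\Z/4$.
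\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $K$ be the $m$-fold suspension of the Spanier--Whitehead dual of $X$, and let $x^\vee\colon K\to S^0$ be the dual of $x$. Suppose that $x\eta_j=0$ for infinitely many $j$, and choose $\U$ to contain the set of these $j$. Then
\[ 0=\Phi\big((\eta_j\circ\Sigma^Nx^\vee)_j\big)=z\circ x^\vee. \]
By Lemma~\ref{lem:moore} this says that $x\otimes v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
The cofiber of $v$ has cells in dimensions $0$, $1$ and $3$, joined by $\Sq^1$ and $\Sq^2$. The Milnor primitive $Q_1$ is nonzero on its bottom class, so its $K(1)$-homology has rank one. It follows that $K(1)_*v\neq0$, and by the K\"unneth theorem $v^{\otimes k}\neq0$.

We show by induction on $i\leq k$ that
\[ x_i=\eta_{j_1}\cdots\eta_{j_i}\,v^{\otimes(k-i)}\in\pi_*\big((\Ss/2)^{\otimes(k-i)}\big) \]
is nonzero, the case $i=0$ having just been proved. For $i<k$ write $x_i=x\otimes v$, where $x=\eta_{j_1}\cdots\eta_{j_i}v^{\otimes(k-i-1)}$. If $x_i\neq0$, then Theorem~\ref{thm:step} shows that $x_{i+1}=x\eta_{j_{i+1}}$ is nonzero for all sufficiently large $j_{i+1}$. The case $i=k$ is the theorem.
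\end{proof}

It is worth recording where the synthetic category was needed. The Adams $E_2$-page and the first Hopf invariant both see $\eta_j$ only through $\eta$, and since $h_1^4=0$ and $\eta^4=0$ this accounts for products of at most three factors. Everything beyond that comes from the extension $2z=w$ in $T$. One would like to obtain it by writing $\eta_j$ as a Toda bracket $\langle\theta_{j-1},2,\eta\rangle$, but $\theta_{j-1}$ does not exist for $j\geq8$ \cite{HHR}. It does exist modulo $\tau^2$. The error this introduces has filtration at least $5$, which is exactly enough for $\Phi$ to ignore it.

Two questions remain open. Theorem~\ref{thm:step} answers Hovey's question only for those $x$ with $x\otimes v\neq0$, and it says nothing about multiples of $4$. We also do not obtain products of arbitrary length at an odd prime, where the role of $\eta_j$ would be played by classes $h_0h_j$ that we do not know to survive.

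\subsection*{Attributions}
The invariant $\phi$ is a truncation of the James--Hopf invariant appearing in the Kahn--Priddy theorem \cite{KP}. Describing Hopf invariants by means of the norm or the Tate diagonal is not new; see \cite{Kle}, and the recent papers \cite{Bal,Ner}. Minami studied the Kervaire classes through the double transfer in \cite{Min}. The calculation in Lemma~\ref{lem:ext} is the usual Toda bracket shuffle carried out modulo $\tau^2$. The resulting extension for $j=6$ appears in \cite{IWX}, and synthetic Kervaire classes modulo powers of $\tau$ are used in \cite{BX}.

\end{document}
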